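\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Question}{Question}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Large Fundamental Groups \& Large Symplectic Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
It is an open question whether the universal cover of a closed symplectically aspherical manifold contains arbitrarily large symplectic balls. We show that it does if the manifold is K\"ahler, without any assumption on the fundamental group. More generally, if a compact K\"ahler manifold has generically large fundamental group, then for every symplectic form taming its complex structure the universal cover contains the standard symplectic $\R^{2n}$ as an open subset of full measure.
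\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of McDuff \cite{McD}, the universal cover of a compact K\"ahler manifold of non-positive sectional curvature is symplectomorphic to the standard $\R^{2n}$. One expects that a trace of this phenomenon survives when the curvature assumption is replaced by a topological one. Recall that a symplectic manifold $(M,\Omega)$ is \emph{symplectically aspherical} if $[\Omega]$ vanishes on $\pi_2(M)$. Its \emph{Gromov width} is the supremum of all $a$ for which the ball $B(a)=\{w\in\C^n \mid \pi|w|^2<a\}$ embeds symplectically into $M$. We know the following as a question of Polterovich:

\begin{Question}
Let $(M,\Omega)$ be a closed, symplectically aspherical manifold. Is the Gromov width of its universal cover infinite?
\end{Question}

There are two known ways of producing large balls in this situation. First, if the lift of $\Omega$ has a primitive of at most linear growth, then the corresponding Liouville flow is complete and inflates any Darboux ball. This applies for example to K\"ahler hyperbolic manifolds \cite{Gro91}. Second, Di Cerbo--Di Cerbo \cite{DD} proved that the Seshadri constants of an ample line bundle on a projective manifold with large \emph{algebraic} fundamental group become arbitrarily large on finite \'etale covers. By McDuff--Polterovich \cite{MP}, see also \cite[Theorem 5.1.22]{Laz}, the same then holds for the Gromov widths. Thus, the first method needs an isoperimetric inequality and the second one needs many finite covers.

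The goal of this paper is to answer the Question for all K\"ahler manifolds. Recall that a real two-form $\Omega$ \emph{tames} a complex structure $J$ if $\Omega(v,Jv)>0$ for all $v\neq0$; in particular, any K\"ahler form does. Our main result is the following:

\begin{Theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq1$, let $\Omega$ be any symplectic form taming the complex structure of $X$ and let $p\colon Y\to X$ be a connected covering. Assume that some point $y\in Y$ is not contained in any compact irreducible analytic subset of positive dimension. Then there exists a symplectic embedding
$$(\R^{2n},\omega_{\mathrm{std}})\hookrightarrow (Y,p^*\Omega)$$
whose image has a complement of measure zero.
\end{Theorem}

Following Koll\'ar \cite{Kol}, see also Campana \cite{Cam}, one says that $X$ has \emph{generically large fundamental group} if a very general point of its universal cover $\widetilde X$ satisfies the assumption of Theorem \ref{thm:main}. We deduce:

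\begin{Corollary}\label{cor:main}
Let $X$ be a compact K\"ahler manifold and let $\Omega$ be a symplectic form taming its complex structure. Assume that
\begin{itemize}
\item[(1)] $(X,\Omega)$ is symplectically aspherical, or that
\item[(2)] $X$ has generically large fundamental group.
\end{itemize}
Then $\widetilde X$ contains the standard $\R^{2n}$ as an open subset of full measure. In particular, its Gromov width is infinite.
\end{Corollary}

In case (2) the form need not become exact on $\widetilde X$, its class need not be rational or of type $(1,1)$, and $\widetilde X$ need not be holomorphically convex. For instance, the result applies to every K\"ahler form on the surfaces of Hu--Wu \cite{HW}, which have no non-trivial finite \'etale cover, and on the fourfold with large fundamental group and non-Stein universal cover constructed in \cite{OAI}. On the other hand, our proof uses the integrability of the complex structure in an essential way. We do not answer the Question for general symplectic manifolds.

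Theorem \ref{thm:main} rests on the following statement, according to which an infinite covering has room for poles of any order:

\begin{Proposition}\label{prop:poles}
Let $(X,\omega)$ be a compact K\"ahler manifold, let $Y\to X$ be a connected covering of infinite degree and let $z$ be local coordinates centred at a point $y\in Y$. For any $s>0$ there exist a compact analytic subset $S\subset Y$ and a continuous function $\varphi\colon Y\to[-\infty,\infty)$ with compact support such that
\begin{itemize}
\item[(1)] $S=\{\varphi=-\infty\}$,
\item[(2)] on $Y\setminus S$ the function $\varphi$ is smooth and $\omega+dd^c\varphi\geq\frac12\omega$,
\item[(3)] $\varphi\leq s\log|z|^2+O(1)$ near $y$.
\end{itemize}
\end{Proposition}

The compactness is used twice: it forces the pole at a point as in Theorem \ref{thm:main} to be isolated, and it allows us to apply Moser's argument on the open manifold $Y$. That infinite volume yields sections of line bundles with high multiplicity is a well-known principle, used for example by Koll\'ar \cite{Kol} and Napier--Ramachandran \cite{NR}. As we have no line bundle at our disposal, we work with Monge--Amp\`ere masses instead, in the spirit of Demailly--P\u{a}un \cite{DP}. The envelopes with prescribed poles which we use were studied on compact manifolds by Ross--Witt Nystr\"om \cite{RWN}.

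The paper is organised as follows: Section \ref{sec:prelim} gathers the results from pluripotential theory and symplectic geometry which we need. In Section \ref{sec:poles} we prove Proposition \ref{prop:poles}. In Section \ref{sec:balls} we convert poles into nested symplectic balls and deduce Theorem \ref{thm:main}.

All manifolds are connected. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $\omega_{\mathrm{std}}=\pi\, dd^c|w|^2$, and we denote a form on $X$ and its pull-back to a covering by the same letter.

\section{Preliminary results}\label{sec:prelim}

\subsection{Some facts from Pluripotential Theory}

Let $(Y,\omega)$ be a K\"ahler manifold of dimension $n$. A function $u$ is \emph{$\omega$-psh} if $u+g$ is plurisubharmonic for every local potential $g$ of $\omega$. If $u$ is bounded, then $(\omega+dd^cu)^n$ is a well-defined positive measure \cite{BT}. The following statements are classical. Their proofs are local and do not require $Y$ to be compact.

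\begin{Theorem}\label{thm:BT}\emph{(Bedford--Taylor, Demailly; see \cite{BT} and \cite[Chapters 3 and 5]{GZ})}
\begin{itemize}
\item[(1)] If $u\leq v$ are bounded $\omega$-psh functions, then
$$\mathbf 1_{\{u=v\}}(\omega+dd^cu)^n\leq(\omega+dd^cv)^n.$$
\item[(2)] Let $f$ be bounded and continuous. Then the supremum $u$ of all $\omega$-psh functions below $f$ is a bounded $\omega$-psh function, and $(\omega+dd^cu)^n=0$ on the open set $\{u<f\}$.
\end{itemize}
\end{Theorem}

Item (1) is a special case of the inequality
$$(\omega+dd^c\max(u,v))^n\geq\mathbf 1_{\{u\geq v\}}(\omega+dd^cu)^n.$$
In the next statement $U(r)\subset\C^n$ is the ball of radius $r$ around the origin.

\begin{Theorem}\label{thm:Hor}\emph{(H\"ormander, Skoda; see \cite[Section 4.4]{Hor} and \cite[Chapter 2]{GZ})}
\begin{itemize}
\item[(1)] For any $c>0$ there exist $\varepsilon,C>0$ such that $\int_{U(3)}e^{-\varepsilon v}\leq C$ for all plurisubharmonic functions $v\leq c$ on $U(4)$ with $\sup_{U(1)}v\geq-c$.
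\item[(2)] There exists $C>0$ such that for every plurisubharmonic function $v$ and every $\bar\partial$-closed $(0,1)$-form $\beta$ on $U(3)$ with $\int|\beta|^2e^{-v}<\infty$ one can solve $\bar\partial G=\beta$ with $\int|G|^2e^{-v}\leq C\int|\beta|^2e^{-v}$.
\end{itemize}
\end{Theorem}

\subsection{Some facts from Symplectic Geometry}

Closed two-forms taming a given complex structure are symplectic, and they form a convex set. We will combine this with the following form of Moser's argument:

\begin{Lemma}\label{lem:Moser}
Let $\Omega_\tau=\Omega_0+d\beta_\tau$, $\tau\in[0,1]$, be symplectic forms on a manifold $Y$, where the $\beta_\tau$ depend smoothly on $\tau$ and are supported in a fixed compact set. Then there is a diffeomorphism $\Psi$ of $Y$ with $\Psi^*\Omega_1=\Omega_0$. If $\iota_\tau\colon\overline{B(a)}\to(Y,\Omega_\tau)$ is a smooth family of symplectic embeddings, then we can arrange that $\Psi\circ\iota_0=\iota_1$.
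\end{Lemma}
\begin{proof}
Moser's vector field has compact support, so it integrates to an isotopy $\Psi_\tau$ with $\Psi_\tau^*\Omega_\tau=\Omega_0$. The maps $\Psi_\tau^{-1}\circ\iota_\tau$ form an isotopy of symplectic embeddings of a closed ball into $(Y,\Omega_0)$. Such an isotopy is induced by a compactly supported Hamiltonian isotopy $H_\tau$, see \cite[Section 3.3]{MS}. Take $\Psi:=\Psi_1\circ H_1$.
\end{proof}

The next statement is due to Li--Zhang \cite{LZ}. We include a short argument.

\begin{Lemma}\label{lem:tame}
Let $\Omega$ be a symplectic form taming the complex structure of a compact K\"ahler manifold $X$. Then $(X,\Omega)$ is symplectomorphic, by a diffeomorphism isotopic to the identity, to $(X,\omega+\sigma)$, where $\omega$ is a K\"ahler form and $\sigma$ is the real part of a holomorphic two-form.
\end{Lemma}
\begin{proof}
By the Hodge decomposition $[\Omega]=\alpha+[\sigma]$, with $\alpha\in H^{1,1}(X,\R)$ and $\sigma$ as in the statement. Choose a K\"ahler form $\kappa_0\leq\Omega^{1,1}$. For any irreducible analytic subset $V$ of dimension $d>0$ and any K\"ahler form $\kappa$ we have
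$$\int_V(\alpha-[\kappa_0])\cdot[\kappa]^{d-1}=\int_V(\Omega^{1,1}-\kappa_0)\wedge\kappa^{d-1}\geq0.$$
By \cite[Corollary 0.3]{DP} these inequalities characterise nef classes. Hence $\alpha-[\kappa_0]$ is nef and $\alpha$ contains a K\"ahler form $\omega$. The forms $\Omega$ and $\omega+\sigma$ are cohomologous and both tame the complex structure. Moser's argument applies to the segment joining them.
\end{proof}

\begin{Theorem}\label{thm:Katok}\emph{(Katok \cite[Basic Lemma]{Kat})}
Let $W$ be a connected symplectic manifold, let $A,A'\subset W$ be compact subsets of equal volume and let $\varepsilon>0$. Then there is a compactly supported Hamiltonian diffeomorphism $H$ of $W$ with $\vol(H(A)\triangle A')<\varepsilon$.
\end{Theorem}

\section{Poles of High Order on Infinite Coverings}\label{sec:poles}

In this section we prove Proposition \ref{prop:poles}. There are three steps:
\begin{itemize}
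\item[(1)] Construct an $\omega$-psh function $u\leq0$ which has a pole of high order at $y$ and vanishes outside a set of finite volume.
\item[(2)] Replace $u$ by a function with analytic polar set, losing an amount of positivity which does not depend on the order of the pole.
\item[(3)] Show that the new function is bounded near infinity and cut it off.
\end{itemize}

We first fix some notation. We may assume that $z$ maps a neighbourhood of $y$ onto the unit ball. Cover $X$ by finitely many charts which contain the closed ball of radius $4$, in such a way that the balls of radius $1$ still cover $X$. Their lifts are charts $\zeta_a$ on $Y$, and we write $U_a(r):=\{|\zeta_a|<r\}$. The covering $(U_a(4))_a$ is locally finite and has bounded multiplicity. On $U_a(4)$ we have $\omega=dd^cg_a$ with $|g_a|$ bounded independently of $a$.

Fix a smooth function $\vartheta\colon\C^n\to[0,1]$ with compact support in $U(2)$ which equals $1$ on $U(1)$, and set $\vartheta_a:=\vartheta\circ\zeta_a$. Denoting by $d_a$ the distance from $y$ to the centre of $U_a(1)$, the function
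$$\varrho:=\frac{\sum_a d_a\vartheta_a}{\sum_a\vartheta_a}\colon Y\to[0,\infty)$$
is smooth and proper. Its first and second derivatives are bounded, because $|d_a-d_b|$ is uniformly bounded for overlapping charts. Choose a smooth function $\theta\colon\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $R\geq1$ the function $\theta_R:=\theta(\varrho/R)$ has compact support, it equals $1$ on any given compact set for $R\gg0$, and
\begin{equation}\label{eq:cutoff}
|d\theta_R|+|dd^c\theta_R|=O(1/R)\quad\text{uniformly on }Y.
\end{equation}

\subsection{Step 1: An Envelope with Support of Finite Volume}

\begin{Lemma}\label{lem:envelope}
For any $t>0$ there exists an $\omega$-psh function $u\leq0$ on $Y$ such that $u\leq t\log|z|^2$ near $y$ and $\int_{\{u<0\}}\omega^n<\infty$.
\end{Lemma}
\begin{proof}
Let $K:=\{|z|\leq\frac12\}$ and let $\chi\geq0$ be a smooth function which is supported in the interior of $K$ and equals $1$ near $y$. For $j\geq2$ set
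$$f_j:=t\chi\log\big(|z|^2+1/j\big)\leq0.$$
These functions are smooth and decrease with $j$. They are plurisubharmonic on a fixed neighbourhood of $y$ and uniformly bounded in $C^2$ away from it. Hence there is $A\geq1$, independent of $j$, with $A\omega+dd^cf_j\geq0$.

Let $u_j$ be the supremum of all $\omega$-psh functions below $f_j$. By (\ref{eq:cutoff}), for $R\gg0$ the function $(\min f_j)\cdot\theta_R$ is $\omega$-psh and lies below $f_j$. Consequently $u_j$ has compact support.

We now estimate the measure $\mu_j:=(\omega+dd^cu_j)^n$. By Theorem \ref{thm:BT}.(2) it is carried by $\{u_j=f_j\}$. Applying Theorem \ref{thm:BT}.(1) to $u_j\leq0$ on $Y\setminus K$ we find
$$\mu_j\leq\mathbf 1_{\{u_j=0\}}\,\omega^n\quad\text{on }Y\setminus K.$$
Applying it to the $A\omega$-psh functions $u_j\leq f_j$ we find
$$\mu_j\leq\mathbf 1_{\{u_j=f_j\}}(A\omega+dd^cu_j)^n\leq(A\omega+dd^cf_j)^n.$$
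By Stokes' theorem this gives $\mu_j(K)\leq M:=A^n\int_K\omega^n$. Let $L$ be a compact neighbourhood of $K\cup\supp u_j$. Using Stokes' theorem once more,
$$\int_L\omega^n=\mu_j(L)\leq M+\int_{L\cap\{u_j=0\}}\omega^n.$$
In other words, $\int_{\{u_j<0\}}\omega^n\leq M$.

The $u_j$ decrease to a function $u$, and $\{u<0\}$ is the increasing union of the sets $\{u_j<0\}$. Thus $\int_{\{u<0\}}\omega^n\leq M$. As $Y$ has infinite volume, $u$ is not identically $-\infty$, and as $Y$ is connected, $u$ is $\omega$-psh. Finally, $u\leq\lim f_j=t\log|z|^2$ near $y$.
\end{proof}

\subsection{Step 2: Regularisation with Uniform Constants}

We use Demailly's method of gluing local Bergman kernels \cite[Section 3]{Dem}. Since $Y$ is not compact and the uniformity of the constants is essential, we give the argument. In the rest of this section, constants called $C$, $C_1$, $\varepsilon$ or $r$ depend neither on $t$ nor on the indices of the charts.

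Let $u$ be as in Lemma \ref{lem:envelope}. By Theorem \ref{thm:Hor}.(1), applied to $u+g_a$, there exist $\varepsilon,C>0$ such that
\begin{equation}\label{eq:Skoda}
\int_{U_a(3)}e^{-\varepsilon u}\omega^n\leq C\qquad\text{whenever $u$ has a zero in $U_a(1)$.}
\end{equation}
Let $\mathcal H_a$ be the Hilbert space of holomorphic functions $F$ on $U_a(3)$ with $\|F\|_a^2:=\int_{U_a(3)}|F|^2e^{-\varepsilon u}\omega^n<\infty$. Choose an orthonormal basis $(F_{a,l})_l$ and set
$$P_a(x):=\sum_l|F_{a,l}(x)|^2=\sup\big\{|F(x)|^2 \ \big|\ \|F\|_a\leq1\big\}.$$
As $e^{-\varepsilon u}\geq1$, the mean value inequality shows that $P_a$ is locally bounded and that $P_a\leq C$ on $U_a(5/2)$. Hence $(F_{a,l})_l$ is a holomorphic map to $\ell^2$. It follows that $P_a$ is smooth and that $dd^c\log P_a\geq0$ wherever $P_a>0$. Moreover, by Cauchy's estimates,
\begin{equation}\label{eq:C2}
\|P_a\|_{C^2(U_a(2))}\leq C.
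\end{equation}

\begin{Lemma}\label{lem:compare}
We have $P_a\leq CP_b$ on $U_a(2)\cap U_b(2)$.
\end{Lemma}
\begin{proof}
Let $x\in U_a(2)\cap U_b(2)$ and let $F\in\mathcal H_a$ with $\|F\|_a\leq1$. There is a uniform $r>0$ such that $D:=\{|\zeta_b-\zeta_b(x)|<2r\}$ lies in $U_a(3)\cap U_b(3)$. Put $\chi:=\vartheta((\zeta_b-\zeta_b(x))/r)$. Using Theorem \ref{thm:Hor}.(2), we solve $\bar\partial G=F\bar\partial\chi$ on $U_b(3)$ with the weight
$$v:=\varepsilon(u+g_b)+2n\log|\zeta_b-\zeta_b(x)|.$$
Since $|\zeta_b-\zeta_b(x)|\geq r$ on the support of $\bar\partial\chi$, we obtain
$$\int_{U_b(3)}|G|^2\,|\zeta_b-\zeta_b(x)|^{-2n}e^{-\varepsilon u}\omega^n\leq C.$$
Now $G$ is holomorphic near $x$ and $e^{-\varepsilon u}\geq1$, so $G(x)=0$. Therefore $\chi F-G$ is an element of $\mathcal H_b$ of uniformly bounded norm which takes the value $F(x)$ at $x$.
\end{proof}

Consider the smooth function $P:=\sum_a\vartheta_a^2P_a$ on $Y$ and let $S:=\{P=0\}$. Every point lies in some $U_b(1)$ and the multiplicity of the covering is bounded. Thus, Lemma \ref{lem:compare} gives
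\begin{equation}\label{eq:compare}
C^{-1}P_a\leq P\leq CP_a\quad\text{on }U_a(2).
\end{equation}
In particular, $S\cap U_a(2)$ is the common zero set of the $F_{a,l}$, and $S$ is a closed analytic subset of $Y$.

\begin{Lemma}\label{lem:positivity}
We have $dd^c\log P\geq-C_1\omega$ on $Y\setminus S$. If $\varepsilon t>n$, then $\log P\leq(\varepsilon t-n)\log|z|^2+O(1)$ near $y$.
\end{Lemma}
\begin{proof}
For finitely many smooth positive functions $h_a$, the Cauchy--Schwarz inequality gives
$$\Big(\sum h_a\Big)\,dd^c\log\sum h_a\ \geq\ \sum h_a\,dd^c\log h_a.$$
We apply this to $h_a=\vartheta_a^2P_a$ at a point of $Y\setminus S$ near which each $\vartheta_a$ is either positive or identically zero. Summing over the indices with $\vartheta_a>0$, we obtain
\begin{align*}
P\,dd^c\log P&\geq\sum_a\vartheta_a^2P_a\,dd^c\log P_a+2\sum_aP_a\big(\vartheta_a\,dd^c\vartheta_a-d\vartheta_a\wedge d^c\vartheta_a\big)\\
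&\geq-C\sum_aP_a\cdot\omega.
\end{align*}
By (\ref{eq:compare}) the right-hand side is at least $-C_1P\omega$. Such points are dense in $Y\setminus S$, so the first assertion follows by continuity.

Suppose that $y\in U_a(3)$ and $F\in\mathcal H_a$. Then $|F|^2|z|^{-2\varepsilon t}$ is integrable near $y$, so $F$ vanishes at $y$ to order greater than $\varepsilon t-n$. The same holds for the holomorphic map $(F_{a,l})_l$, which proves the second assertion.
\end{proof}

\subsection{Step 3: Conclusion of the Proof}

The sets $U_a(1)$ have volume bounded from below and cover $Y$ with bounded multiplicity. Since $\{u<0\}$ has finite volume, it contains only finitely many of them. For every other index, (\ref{eq:Skoda}) says that $\|1\|_a^2\leq C$, so that $P_a\geq1/C$. Hence $P\geq1/C$ outside a compact set. It follows that $S$ is compact and, by (\ref{eq:C2}), that $\log P$ is bounded in $C^2$ outside a compact set.

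In view of (\ref{eq:cutoff}) and Lemma \ref{lem:positivity}, for $R\gg0$ we therefore have $\theta_R=1$ near $S\cup\{y\}$ and
$$dd^c(\theta_R\log P)\geq-(C_1+1)\omega\quad\text{on }Y\setminus S.$$
Thus
$$\varphi:=\frac{\theta_R\log P}{2(C_1+1)}$$
has compact support and satisfies items (1) and (2) of Proposition \ref{prop:poles}. As $\varepsilon$ and $C_1$ do not depend on $t$, we may choose $t$ with $\varepsilon t-n\geq2(C_1+1)s$. Then item (3) holds as well.\qed

\section{Symplectic Balls in Infinite Coverings}\label{sec:balls}

In this section we prove Theorem \ref{thm:main}. An isotopy of $X$ lifts to $Y$, so by Lemma \ref{lem:tame} we may assume that $\Omega=\omega+\sigma$, where $\omega$ is K\"ahler and $\sigma$ is closed with vanishing $(1,1)$-part. The assumption on $y$ implies that $Y$ is not compact, so Proposition \ref{prop:poles} applies.

\subsection{From Poles to Balls}

Fix coordinates $z$ centred at $y$ and defined near $\{|z|\leq1\}$. On this ball write $\omega=dd^cg$ and $\sigma=d\lambda$ with $|\lambda|=O(|z|)$. With $\vartheta$ as in Section \ref{sec:poles} and $0<\rho<\frac12$, put
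$$\sigma_\rho:=\sigma-d\big(\vartheta(z/\rho)\lambda\big).$$
This form vanishes on $\{|z|<\rho\}$, equals $\sigma$ outside $\{|z|<2\rho\}$ and is bounded independently of $\rho$. Hence we can fix $\Lambda>0$ such that $\Lambda\,dd^c|z|^2+\sigma_\rho$ tames the complex structure on $\{|z|<1\}$ for all $\rho$.

For $s,\delta>0$ consider the strictly plurisubharmonic function
$$h_{s,\delta}(z):=s\log(|z|^2+\delta)+\Lambda|z|^2$$
on $\C^n$, together with the map
$$z\mapsto w=\frac1{\sqrt\pi}\Big(\frac{s}{|z|^2+\delta}+\Lambda\Big)^{1/2}z.$$
This map is a diffeomorphism of $\C^n$ which pulls back $\pi\,d^c|w|^2$ to $d^ch_{s,\delta}$. Its inverse is therefore a symplectomorphism
$$\iota_{s,\delta}\colon(\C^n,\omega_{\mathrm{std}})\to(\C^n,dd^ch_{s,\delta}),$$
depending smoothly on $(s,\delta)$. Since $\pi|w|^2\geq s|z|^2/(|z|^2+\delta)$, we have
\begin{equation}\label{eq:small}
\iota_{s,\delta}\big(\overline{B(a)}\big)\subseteq\{|z|^2\leq a\delta\}\qquad\text{whenever }s\geq a+1.
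\end{equation}

We glue this model into $Y$ by the maximum construction which is familiar from the compact case, see for example \cite{WN}.

\begin{Lemma}\label{lem:glue}
For any $s>0$ there exist $\rho_s>0$ and one-forms $\beta_{s,\delta}$ on $Y$, depending smoothly on $\delta\in(0,1]$ and supported in a compact set independent of $\delta$, such that
\begin{itemize}
\item[(1)] $\Omega_{s,\delta}:=\Omega+d\beta_{s,\delta}$ tames the complex structure of $Y$,
\item[(2)] $\Omega_{s,\delta}=dd^ch_{s,\delta}$ on $\{|z|<\rho_s\}$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\varphi$ and $S$ be given by Proposition \ref{prop:poles} for the number $s+1$. The irreducible components of $S$ are compact, so by our assumption $y$ is an isolated point of $S$. Choose $r<1$ such that $D:=\{|z|\leq r\}$ meets $S$ only in $y$.

Let $\widetilde\max\colon\R^2\to\R$ be a regularised maximum: it is smooth, convex and non-decreasing in both variables, it commutes with adding a constant to both variables, and it agrees with $\max$ when its arguments differ by at least $1$. Choose $A\geq2$ so large that
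$$\max\big(h_{s,1}-g-A,\,-A\big)\leq\varphi-2\quad\text{on }\partial D,$$
and define
$$\varphi_\delta:=\begin{cases}\widetilde\max(\varphi,\ h_{s,\delta}-g-A)&\text{on }D,\\ \widetilde\max(\varphi,\ -A)&\text{on }Y\setminus D.\end{cases}$$
Both expressions equal $\varphi$ near $\partial D$, and near $S$ they equal their second argument. Hence $\varphi_\delta$ is smooth, jointly in $\delta$ and the point of $Y$. It vanishes outside $D\cup\supp\varphi$. At every point of $Y\setminus S$, the form $\omega+dd^c\varphi_\delta$ dominates a convex combination of $\omega+dd^c\varphi$ and one of the forms $dd^ch_{s,\delta}$ or $\omega$. Near $S$ it equals one of the latter two. Thus it is a K\"ahler form.

As $\varphi\leq(s+1)\log|z|^2+O(1)$, there is $\rho_s<r/2$ such that
$$\varphi+1\leq s\log|z|^2-g-A\leq h_{s,\delta}-g-A\quad\text{on }\{|z|<2\rho_s\}$$
for all $\delta$. On this ball $\omega+dd^c\varphi_\delta=dd^ch_{s,\delta}\geq\Lambda\,dd^c|z|^2$. Set
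$$\beta_{s,\delta}:=d^c\varphi_\delta-\vartheta(z/\rho_s)\lambda,\quad\text{so that}\quad\Omega_{s,\delta}=\omega+dd^c\varphi_\delta+\sigma_{\rho_s}.$$
Item (2) is clear. Item (1) holds on $\{|z|<2\rho_s\}$ by the choice of $\Lambda$. It holds elsewhere because there $\sigma_{\rho_s}=\sigma$ has no $(1,1)$-part.
\end{proof}

By (\ref{eq:small}) and Lemma \ref{lem:Moser}, this already shows that $(Y,\Omega)$ has infinite Gromov width. We now arrange the balls to be nested.

\begin{Proposition}\label{prop:embedding}
There exists a symplectic embedding $e\colon\R^{2n}\to(Y,\Omega)$.
\end{Proposition}
\begin{proof}
For every integer $j\geq1$ choose $\delta_j\in(0,1]$ such that
$$j\delta_j<\min(\rho_{j+1},\rho_{j+2})^2.$$
Put $\Omega^j:=\Omega_{j+1,\delta_j}$ and $\iota^j:=\iota_{j+1,\delta_j}$. By (\ref{eq:small}), $\iota^j$ embeds $\overline{B(j)}$ symplectically into $(Y,\Omega^j)$. We join $\Omega^j$ to $\Omega^{j+1}$ by two paths of taming forms.

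The first is the segment from $\Omega_{j+1,\delta_j}$ to $\Omega_{j+2,\delta_j}$. On $\{|z|<\min(\rho_{j+1},\rho_{j+2})\}$ it consists of the forms $dd^ch_{s,\delta_j}$ with $j+1\leq s\leq j+2$. So it comes with the symplectic embeddings $\iota_{s,\delta_j}$ of $\overline{B(j)}$.

The second consists of the forms $\Omega_{j+2,\delta}$ with $\delta$ between $\delta_j$ and $\delta_{j+1}$. For these values $j\delta<\rho_{j+2}^2$. So it comes with the symplectic embeddings $\iota_{j+2,\delta}$ of $\overline{B(j)}$.

Applying Lemma \ref{lem:Moser} twice, we obtain symplectomorphisms
$$\Psi_j\colon(Y,\Omega^j)\to(Y,\Omega^{j+1})\quad\text{with}\quad\Psi_j\circ\iota^j=\iota^{j+1}\text{ on }\overline{B(j)}.$$
The segment from $\Omega$ to $\Omega^1$ likewise gives a symplectomorphism $\Psi_0\colon(Y,\Omega)\to(Y,\Omega^1)$. Then the maps
$$e^j:=(\Psi_{j-1}\circ\dots\circ\Psi_0)^{-1}\circ\iota^j\colon\overline{B(j)}\to(Y,\Omega)$$
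are symplectic embeddings and $e^{j+1}$ extends $e^j$. Their union is the required embedding.
\end{proof}

\subsection{Filling the Covering}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K_1\subseteq K_2\subseteq\dots$ be compact sets exhausting $Y$. Let $e_0:=e$ be as in Proposition \ref{prop:embedding} and let $a_0:=1$. We construct symplectic embeddings $e_k\colon\R^{2n}\to Y$ and numbers $a_k\geq a_{k-1}+1$ such that
\begin{equation}\label{eq:fill}
e_k=e_{k-1}\text{ on }\overline{B(a_{k-1})}\quad\text{and}\quad\vol\big(K_k\setminus e_k(\overline{B(a_k)})\big)<2/k.
\end{equation}
Here volumes are taken with respect to $\Omega^n$.

The complement $W$ of the smoothly embedded closed ball $e_{k-1}(\overline{B(a_{k-1})})$ is connected. Choose a compact set $A'\subseteq K_k\cap W$ which misses less than $1/k$ of the volume of $K_k\cap W$. The open set $W\cap e_{k-1}(\R^{2n})$ has infinite volume, so it contains a compact set $A$ with $\vol A=\vol A'$. Let $H$ be given by Theorem \ref{thm:Katok} for $\varepsilon=1/k$ and extend it to $Y$ by the identity. Then $e_k:=H\circ e_{k-1}$ satisfies (\ref{eq:fill}) as soon as $e_{k-1}^{-1}(A)\subseteq B(a_k)$.

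By (\ref{eq:fill}) the $e_k$ stabilise on every ball. Their limit is a symplectic embedding of $\R^{2n}$ whose image contains almost every point of each $K_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Case (2) is immediate from Theorem \ref{thm:main}. In case (1), the form $\Omega$ is exact on $\widetilde X$ by the Hurewicz theorem. Suppose that $V\subseteq\widetilde X$ is a compact irreducible analytic subset of dimension $d>0$. Then $\int_V\Omega^d=0$ by Stokes' theorem. But $\Omega$ tames the complex structure of the smooth locus of $V$, so $\Omega^d$ is a positive volume form there. This contradiction shows that Theorem \ref{thm:main} applies to any point of $\widetilde X$.
\end{proof}

\begin{Remark}
In the situation of Corollary \ref{cor:main}, let $X_i\to X$ be a tower of finite coverings with $\bigcap_i\pi_1(X_i)=\{1\}$. Any compact subset of $\widetilde X$ injects into $X_i$ for $i\gg0$. Hence the Gromov widths of the closed manifolds $(X_i,\Omega)$ tend to infinity. For rational K\"ahler classes and large fundamental groups, this is the consequence of \cite{DD} recalled in the introduction.
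\end{Remark}

Proposition \ref{prop:poles} holds on every infinite covering. This is not true of Theorem \ref{thm:main}:

\begin{Example}
Let $E$ be an elliptic curve and endow $X=\mathbb P^1\times E$ with a product K\"ahler form for which $\mathbb P^1$ has area $1$. By the non-squeezing theorem \cite{Gro85}, the Gromov width of $\widetilde X=\mathbb P^1\times\C$ is at most $1$. Accordingly, for $s>1$ the polar set $S$ in Proposition \ref{prop:poles} contains the whole rational curve through $y$, and the pole at $y$ is not isolated.
\end{Example}

\end{document}
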